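\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[Tyurin degenerations and Reid's conjecture]{Tyurin degenerations, rational curves and Reid's conjecture for Calabi-Yau threefolds}
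\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reid conjectured that every simply connected Calabi-Yau threefold can be taken to a connected sum of copies of $S^3\times S^3$ by contracting rational curves and smoothing. We prove this for every Calabi-Yau threefold obtained by smoothing a projective union of two Fano threefolds along an anticanonical K3 surface. More generally, we prove it for Tyurin degenerations whose components are blow-ups of semi-Fano threefolds along irrational curves, provided that the K3 surface is not rigid. We do so by constructing, on a deformation of the threefold, disjoint $(-1,-1)$-curves which generate the integral second homology.
\end{abstract}
\maketitle

\section{Introduction}

Our purpose is to show that a Calabi-Yau threefold which degenerates to a union of two Fano threefolds can be turned into a connected sum of copies of $S^3\times S^3$, by a deformation followed by a single conifold transition.

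Throughout, a \emph{Calabi-Yau threefold} is a smooth complex projective threefold $V$ with $\omega_V\cong\calO_V$ and $H^1(V,\calO_V)=0$. A \emph{$(-1,-1)$-curve} is a smooth rational curve with normal bundle $\calO(-1)^{\oplus2}$. Disjoint $(-1,-1)$-curves in $V$ can be contracted to nodes. By work of Friedman \cite{F1,F2} and Tian \cite{Ti}, the nodal threefold can be smoothed if the classes of the curves satisfy a linear relation with no zero coefficient. This \emph{conifold transition} kills the classes of the curves. So if $V$ is simply connected and the curves generate $H_2(V,\ZZ)$, the result is a non-K\"ahler manifold diffeomorphic to a connected sum $\#_g(S^3\times S^3)$.

Reid \cite{Re} speculated that this can be done for every simply connected Calabi-Yau threefold, possibly after deformations and birational modifications, and that the resulting manifolds have irreducible moduli. We refer to the first of these statements as \emph{Reid's conjecture}. Its difficulty lies in finding the curves. They have to be smooth, infinitesimally rigid and disjoint, and they have to generate homology over $\ZZ$.

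One may therefore ask for a geometric condition on $V$, independent of any presentation by equations, which forces such curves to exist. We show that a suitable degeneration is enough.

The result is as follows. Let $V$ degenerate, with smooth projective total space, to a union $X_1\cup_ZX_2$ of two threefolds meeting along an anticanonical K3 surface. Suppose that each $X_i$ is obtained from a Fano or semi-Fano threefold $Y_i$ by blowing up curves of positive genus in $Z$. Suppose also that the divisors on $X_1$ and $X_2$ span a sublattice of $\Pic(Z)$ of rank at most $19$. Then Reid's conjecture holds for $V$ (Theorem \ref{thm:main}). For the smoothing of a union of two Fano threefolds these hypotheses hold automatically (Corollary \ref{cor:fano}). The two Fano threefolds need not lie in a common ambient fourfold, and they may induce different lattices on $Z$.

The first construction of many $(-1,-1)$-curves was given by Clemens \cite{Cl} on the quintic, and was refined by Katz \cite{Ka}. Friedman \cite{F2} used these curves to pass from the quintic to $\#_g(S^3\times S^3)$, and Lu and Tian \cite{LT} gave further examples. Clemens' method has since been applied to other complete intersections by Oguiso \cite{Og}, Ekedahl, Johnsen and Sommervoll \cite{EJS}, Kley \cite{Kl} and Knutsen \cite{Kn}. It takes a rational curve on a special K3 surface, and uses equations to place that surface in a nodal threefold. As far as we know, the earlier cases of Reid's conjecture all concern explicit families of this kind. Recent work such as \cite{AGNT} treats the different problem of connecting projective threefolds to one another. We borrow from Clemens the idea of starting on a special K3 surface. In place of equations we use the smoothing construction of Kawamata and Namikawa \cite{KN}, in the form studied by Tyurin \cite{Ty} and Lee \cite{Le}.

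\medskip

We proceed in the following order. In Section \ref{sec:setup} we deform the central fibre and compute the second homology of $V$. This reduces the problem to finding rational curves in $Y_1$ which meet $Z$ only along the blown up curves.

Section \ref{sec:K3} is about the K3 surface. We produce smooth rational curves $R$ on small deformations of $Z$, with prescribed class modulo any integer. Using Grothendieck's Lefschetz theorem, we arrange that $R$ does not extend to a fixed infinitesimal neighbourhood of $Z$ in $Y_1$.

In Section \ref{sec:curves} we push $R$ off $Z$. This involves choosing a finite set of points on $R$. The obstruction to extending $R$ is a polynomial in these points, and the resulting curve is rigid whenever the polynomial does not vanish. We then show that each new curve can be made disjoint from the earlier ones.

Section \ref{sec:transitions} contains the main theorem and its applications. Section \ref{sec:discussion} explains which cases remain open.

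\section{Setup and preliminary results}\label{sec:setup}

We first describe the degenerations to which our results apply.

\subsection{Tyurin degenerations of Fano type}

Following \cite{CHNP}, a smooth projective threefold $Y$ is \emph{semi-Fano} if $-K_Y$ is nef and big and the morphism $Y\to\overline Y$ to the anticanonical model contracts no divisor to a point. Such a $Y$ is simply connected, and $H^j(Y,\calO_Y)=0$ for $j>0$.

\begin{lemma}\label{lem:lefschetz}
If $Y$ is semi-Fano and $Z\in|-K_Y|$, then $H_j(Y,Z;\ZZ)\cong H^{6-j}(Y\setminus Z,\ZZ)$ vanishes for $j\le2$.
\end{lemma}

\begin{proof}
The divisor $Z$ is the pull-back of an ample divisor $\overline Z\subset\overline Y$. So $Y\setminus Z$ has a proper semismall map to the affine variety $\overline Y\setminus\overline Z$. By \cite[Part II, Theorem 1.1*]{GM}, it has the homotopy type of a CW complex of dimension at most $3$.
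\end{proof}

\begin{definition}\label{def:tyurin}
A \emph{Tyurin degeneration} of $V$ is a projective morphism $\calV\to\Delta$ from a complex manifold to a disc, with two properties. The fibres over $t\neq0$ are Calabi-Yau threefolds, one of which is $V$. The central fibre is a reduced normal crossings union $X_1\cup_ZX_2$, where $Z$ is a K3 surface which is anticanonical in each $X_i$.

The degeneration is of \emph{Fano type} if, for $i=1,2$, there is a semi-Fano threefold $Y_i$ containing $Z$ as an anticanonical divisor, such that $X_i$ is obtained from $Y_i$ by successively blowing up smooth irreducible curves of positive genus in $Z$. Here $Z$ is identified at each stage with its strict transform, and we allow $X_i=Y_i$.
\end{definition}

Fix a degeneration of Fano type. Let $C_1,\dots,C_k$ be the curves blown up on the two sides together, and put $H_i=-K_{Y_i}|_Z$. The two normal bundles of $Z$ in the central fibre are dual, so
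\begin{equation}\label{eq:dss}
C_1+\dots+C_k\sim H_1+H_2.
\end{equation}
In particular $k\ge1$. Write $\Lambda=H^2(Z,\ZZ)=H_2(Z,\ZZ)$. Let $M\subset\Lambda$ be the smallest primitive sublattice containing the images of $\Pic(X_1)$ and $\Pic(X_2)$. It contains the $H_i$, the $C_a$ and an ample class, so it is hyperbolic. Its rank $\rho$ will be called the \emph{rank} of the degeneration. We always have $\rho\le20$, and \emph{we assume from now on that $\rho\le19$}.

\subsection{Deforming the central fibre}

Let $D$ be the submanifold of the Kuranishi space of $Z$ over which $M$ stays algebraic. It has dimension $20-\rho\geq1$. We shrink $D$, and the other parameter spaces below, without further comment. The next lemma is due to Beauville \cite{Be} in the Fano case; see also \cite[Section 6]{CHNP}.

\begin{lemma}\label{lem:pairs}
The family of K3 surfaces over $D$ extends to a deformation of each pair $(Y_i,Z)$.
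\end{lemma}

\begin{proof}
We have $T_{Y_i}(-\log Z)\cong\Omega^2_{Y_i}(\log Z)$. The obstruction space $H^2(\Omega^2_{Y_i}(\log Z))$ is a Hodge piece of $H^4(Y_i\setminus Z,\CC)$, which is zero by Lemma \ref{lem:lefschetz}. The differential of the map to the Kuranishi space of $Z$ is the first arrow in the residue sequence
\[H^1(\Omega^2_{Y_i}(\log Z))\longrightarrow H^1(\Omega^1_Z)\longrightarrow H^2(\Omega^2_{Y_i}).\]
Its image is the orthogonal complement of $\Pic(Y_i)$. So the deformation space of the pair submerses onto the locus where $\Pic(Y_i)$ stays algebraic on $Z$. This locus contains $D$, and we take a local section.
\end{proof}

Since $C_a$ has positive genus, $|C_a|$ is base-point free and $H^1(\calO_Z(C_a))=0$ \cite{SD}. So the products of linear systems $\prod_a|C_a|$ form a bundle over $D$. Let $S$ be a small polydisc in this bundle, centred at the given curves. The projection $S\to D$ is a submersion.

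A point $s\in S$ determines $Z_s$, $Y_{i,s}$ and smooth curves $C_{a,s}$, and hence the blow-ups $X_{i,s}$. Moving $s$ in a fibre of $S\to D$ changes only the curves. The systems $|C_{a,s}|$ remain base-point free. The divisors $-K_{Y_{i,s}}$ remain semiample and big, because their multiples have no higher cohomology at $s=0$.

\begin{proposition}\label{prop:family}
There is a flat projective family over $S\times\Delta$ which restricts to $\calV$ over $\{0\}\times\Delta$, and whose restriction to each $\{s\}\times\Delta$ is a Tyurin degeneration with central fibre $X_{1,s}\cup_{Z_s}X_{2,s}$. Its fibres $V_{s,t}$, for $t\ne0$, are deformation equivalent to $V$.
\end{proposition}

\begin{proof}
Write $X_0=X_1\cup_ZX_2$. Then $\omega_{X_0}$ is trivial and $H^1(\calO_{X_0})=H^2(\calO_{X_0})=0$. The parameter $t$ trivializes $N_{Z/X_1}\otimes N_{Z/X_2}$, and we extend this trivialization over $S$. The given families over $S\times\{0\}$ and $\{0\}\times\Delta$ then become log smooth deformations of the same log variety $X_0$.

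Such deformations are unobstructed, by \cite[proof of Theorem 4.2]{KN} or \cite{FP}. So their functor has a hull $\CC[[t,u_1,\dots,u_e]]$. Our two families are induced by maps $(t,u)=(0,\varphi(s))$ and $u=\psi(t)$. The map $u=\varphi(s)+\psi(t)$ gives a formal family over $S\times\Delta$ extending both.

Choose a convergent classifying map from $(S\times\{0\})\cup(\{0\}\times\Delta)$ to the Kuranishi space of $X_0$. By versality it extends formally to $S\times\Delta$. By Artin's theorem \cite{Ar} it then has a convergent extension.

Near a point of $Z$, the resulting family has an equation $xy=f(s,t,z)$, where $z$ denotes coordinates on $Z$. Here $f(s,0,z)=0$, and $f(0,t,z)$ is $t$ times a unit. So $f$ is $t$ times a unit. Finally, the vanishing of $H^1(\calO_{X_0})$ and $H^2(\calO_{X_0})$ implies that nearby fibres have trivial canonical bundle and that an ample line bundle on $X_0$ extends.
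\end{proof}

It will be convenient to put all the blow-ups on one side. Fix $s$, and let $E\to C$ be the last exceptional divisor in $X_{2,s}$. Its normal bundle in the total space over $\{s\}\times\Delta$ restricts to $\calO(-1)^{\oplus2}$ on each fibre of $E\to C$. So $E$ can be flopped in the category of complex manifolds. The flop contracts $E$ in $X_{2,s}$, blows up $C$ in $X_{1,s}$, and leaves the fibres $V_{s,t}$ unchanged.

After repeating this, the central fibre is $X_s\cup_{Z_s}Y_{2,s}$, where $\pi\colon X_s\to Y_{1,s}$ is an iterated blow-up along all the $C_{a,s}$. From here on we write $Y_s=Y_{1,s}$. We denote by $\calZ\subset\calY$ the total spaces of the families $Z_s\subset Y_s$ over $S$.

\subsection{Admissible curves}

Fix a tubular neighbourhood of $\calZ$ in $\calY$ over $S$, with fibres $U_s$. Then $H_2(U_s,\ZZ)=\Lambda$. Define
\[G=\Big\{(\gamma;d_1,\dots,d_k)\in\Lambda\oplus\ZZ^k\ :\ \sum_ad_a=H_1\cdot\gamma\Big\}.\]

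\begin{definition}
A smooth rational curve $\Gamma\subset U_s$ is \emph{admissible} if
\begin{enumerate}
\item it meets $Z_s$ transversally, and each point of $\Gamma\cap Z_s$ lies on exactly one of the curves $C_{a,s}$;
\item its strict transform $\widetilde\Gamma\subset X_s$ is a $(-1,-1)$-curve.
\end{enumerate}
Its \emph{type} is $([\Gamma];d_1,\dots,d_k)\in G$, where $d_a=\#(\Gamma\cap C_{a,s})$.
\end{definition}

By (1), the curve $\widetilde\Gamma$ is disjoint from $Z_s$. By (2), it deforms uniquely with $s$. So an admissible curve extends to a family of admissible curves, of constant type, over a neighbourhood of $s$.

\begin{proposition}\label{prop:topology}
Let $\Gamma_1,\dots,\Gamma_N\subset Y_s$ be disjoint admissible curves, and let $t\neq0$ be small. Then $V_{s,t}$ is simply connected and contains disjoint $(-1,-1)$-curves $\Gamma'_1,\dots,\Gamma'_N$. Moreover, there is a surjection $G\to H_2(V_{s,t},\ZZ)$ which takes the type of $\Gamma_j$ to $[\Gamma'_j]$.
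\end{proposition}

\begin{proof}
We drop $s$ from the notation. The degeneration is a submersion along $X\setminus Z$, so the curves $\widetilde\Gamma_j$ deform to disjoint $(-1,-1)$-curves $\Gamma'_j\subset V_t$. As a smooth manifold, $V_t$ is obtained by removing small tubular neighbourhoods of $Z$ from $X$ and $Y_2$ and identifying the boundaries. In this description $\Gamma'_j$ is homologous to $\widetilde\Gamma_j$.

The fundamental groups of $X\setminus Z$ and $Y_2\setminus Z$ are normally generated by meridians of $Z$. The meridian is trivial in $X\setminus Z$, because a fibre of the last exceptional divisor is a sphere meeting $Z$ transversally once. So $V_t$ is simply connected.

Put $\widetilde U=\pi^{-1}(U)$ and $W=\widetilde U\setminus Z$. Up to homotopy $W$ is a subset of $V_t$. By excision and Lemma \ref{lem:lefschetz},
\[H_2(V_t,W)\cong H_2(Y_1,Z)\oplus H_2(Y_2,Z)=0.\]
So $H_2(W)\to H_2(V_t)$ is surjective.

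Let $E_a$ be the total transform of the exceptional divisor over $C_a$. The map $\beta\mapsto(\pi_*\beta;\beta\cdot E_1,\dots,\beta\cdot E_k)$ identifies $H_2(\widetilde U)$ with $\Lambda\oplus\ZZ^k$. The Thom isomorphism gives an exact sequence
\[0=H_1(Z)\longrightarrow H_2(W)\longrightarrow H_2(\widetilde U)\xrightarrow{\ \cdot Z\ }\ZZ.\]
Since $\beta\cdot Z=H_1\cdot\pi_*\beta-\sum_a\beta\cdot E_a$, we obtain $H_2(W)=G$. The class of $\widetilde\Gamma_j$ in this group is the type of $\Gamma_j$.
\end{proof}

Our task is thus to find disjoint admissible curves whose types generate $G$.

\section{Rational curves on the K3 surface}\label{sec:K3}

The admissible curves will be small deformations of curves lying in $Z_s$. We construct the latter in this section.

\subsection{Roots}

A \emph{root} is a class $R\in\Lambda$ with $R^2=-2$. We call it \emph{good} if its image in the free abelian group $\Lambda/M$ is primitive.

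\begin{lemma}\label{lem:good}
The good roots generate $\Lambda$.
\end{lemma}

\begin{proof}
Choose a primitive vector $x\in M^\perp$. Any root $R$ with $x\cdot R=1$ is good. The isometry group of $\Lambda$ is transitive on primitive vectors of given square. So we may write $\Lambda=\langle e,f\rangle\oplus\Lambda'$, with $e^2=f^2=0$, $e\cdot f=1$ and $x=e+cf$. The lattice $\Lambda'$ is the sum of two hyperbolic planes and two copies of $E_8$. It is generated by its roots and represents every even integer.

For every root $\delta\in\Lambda'$, the root $f+\delta$ is good. Choose roots $\delta,\delta'$ whose sum is a root. The identity
\[f=(f+\delta)+(f+\delta')-(f+\delta+\delta')\]
shows that the span of the good roots contains $f$, and hence $\Lambda'$. It also contains $e$, because $e+(1-c)f+u$ is a good root for any $u\in\Lambda'$ with $u^2=2c-4$.
\end{proof}

For $s\in S$, let $\Xi_s$ be the set of vectors $r+w$ such that
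\[r\in M_\RR\text{ is ample on }Z_s,\qquad w\in H^{1,1}(Z_s,\RR)\cap M^\perp,\qquad r^2+w^2=0.\]
The space $H^{1,1}(Z_s,\RR)\cap M^\perp$ is negative definite of dimension $20-\rho\ge1$, and $\Xi_s$ is stable under $w\mapsto-w$. Hence $\Xi_s$ spans $H^{1,1}(Z_s,\RR)$. Fix a Euclidean norm $|\cdot|$ on $\Lambda_\RR$.

\begin{lemma}\label{lem:roots}
Let $s\in S$ and $\xi\in\Xi_s$. Let $R_0$ be a good root and $p$ a positive integer. Then there are points $s_\nu\to s$ and smooth rational curves $R_\nu\subset Z_{s_\nu}$, for $\nu\geq1$, such that
\begin{enumerate}
\item $[R_\nu]$ is a good root congruent to $R_0$ modulo $p\Lambda$;
\item $|R_\nu|\to\infty$ and $R_\nu/|R_\nu|\to\xi/|\xi|$;
\item every root in $\Pic(Z_{s_\nu})$ orthogonal to $H_1$ lies in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find the classes. Rational rays are dense in the isotropic cone of $\Lambda_\RR$. So there is an isotropic $e\in\Lambda$, with direction as close to that of $\xi$ as we wish, such that $e\cdot R_0\neq0$ and the images of $e$ and $R_0$ in $\Lambda/M$ are independent. Since $\xi$ is not orthogonal to $M$, we may assume that $e$ is not either. Then $e^\perp$ surjects rationally onto $\Lambda/M$, which has rank at least $3$. The form on $e^\perp$ takes both signs. Hence there is $v\in e^\perp$ with $v^2(e\cdot R_0)<0$, such that $R_0,v,e$ are independent in $\Lambda/M$.

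Eichler transvections take $R_0$ to the roots
\[R(n)=R_0+n\big((e\cdot R_0)v-(v\cdot R_0)e\big)-\tfrac12n^2v^2(e\cdot R_0)\,e,\qquad n\in\ZZ.\]
Their directions tend to that of $e$. Choose a homomorphism $\lambda\colon\Lambda/M\to\ZZ$ which kills $v$ and $e$ and has $c:=\lambda(R_0)\ne0$. Take $n$ divisible by $pc$, so that $R(n)\equiv R_0$ modulo $pc\Lambda$. A prime dividing the image of $R(n)$ in $\Lambda/M$ must divide $\lambda(R(n))=c$. It would then divide the image of $R_0$, which is impossible. So $R(n)$ is good. A diagonal argument now gives classes $R_\nu$ satisfying (1) and (2).

Write $R_\nu=r_\nu+w_\nu$ and $\xi=r+w$ in $M_\RR\oplus M_\RR^\perp$. The period of $w$ is a holomorphic function on $S$ which vanishes at $s$ with non-zero differential. So the hypersurfaces on which $R_\nu$ is algebraic pass through points $s_\nu\to s$. The lattice $M+\ZZ R_\nu$ is primitive, so for a very general choice of $s_\nu$ on its hypersurface we have
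\[\Pic(Z_{s_\nu})=M+\ZZ R_\nu.\]
Ampleness is open in $S\times M_\RR$. After discarding finitely many terms, $r_\nu$ is therefore ample on $Z_{s_\nu}$.

Let $\delta$ be a root in $\Pic(Z_{s_\nu})$. Write $\delta=\delta_M+aw_\nu$, with $\delta_M\in M_\QQ$ and $a\in\ZZ$. If $a\neq0$, then
\begin{equation}\label{eq:root}
\delta_M^2=-2+a^2(r_\nu^2+2)\ge r_\nu^2>0.
\end{equation}
By the Hodge index theorem $\delta\cdot H_1\neq0$, which proves (3).

Finally, $R_\nu$ is effective, since $r_\nu\cdot R_\nu=r_\nu^2>0$. It has a component $\delta$ with $R_\nu\cdot\delta<0$, and this component is a smooth rational curve. From $R_\nu\cdot\delta=r_\nu\cdot\delta+aw_\nu^2$ we see that $a\neq0$. The Hodge index theorem and \eqref{eq:root} then give $r_\nu\cdot\delta\ge r_\nu^2=r_\nu\cdot R_\nu$. As $r_\nu$ is ample, this forces $R_\nu=\delta$.
\end{proof}

\subsection{Infinitesimal neighbourhoods}

Let $Z_s^{(\ell)}\subset Y_s$ be the divisor $(\ell+1)Z_s$, and consider the natural map
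\[\epsilon_{\ell,s}\colon\Lambda_\CC=H^2(Z_s,\CC)\longrightarrow H^2(Z_s^{(\ell)},\calO).\]
By the exponential sequence, a line bundle on $Z_s$ extends to $Z_s^{(\ell)}$ if and only if $\epsilon_{\ell,s}$ kills its class.

Since $H_1$ is nef and big, $H^1(Z_s,-jH_1)=0$ for all $j\ge0$. So $H^1(Z_s^{(\ell)},\calO)=0$, and the dimension of $H^2(Z_s^{(\ell)},\calO)$ is independent of $s$. Thus the targets of the maps $\epsilon_{\ell,s}$ form a vector bundle on $S$, and $\epsilon_{\ell,s}$ depends holomorphically on $s$.

\begin{lemma}\label{lem:nonextension}
Every non-empty open set $S'\subset S$ contains a point $s$ such that, for some $\ell$, the map $\epsilon_{\ell,s}$ is non-zero on $H^{1,1}(Z_s,\RR)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:roots}, there is $s\in S'$ such that $\Pic(Z_s)$ contains a non-zero class $x\in M^\perp$, while every root in $\Pic(Z_s)$ orthogonal to $H_1$ lies in $M$. We drop $s$ from the notation, and suppose that $\epsilon_\ell(x)=0$ for all $\ell$.

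Let $\mu\colon Y\to\overline Y$ be the anticanonical morphism, so that $Z=\mu^*\overline Z$ for an ample Cartier divisor $\overline Z$. The threefold $\overline Y$ has rational singularities, and in particular is Cohen-Macaulay. The projection formula gives $R\mu_*\calO_{Z^{(\ell)}}=\calO_{\overline Z^{(\ell)}}$ for all $\ell$. So $\overline Z$ is a normal surface with rational singularities. The curves contracted by $Z\to\overline Z$ are roots orthogonal to $H_1$, so $x$ has degree zero on them. Hence $x$ is the pull-back of a line bundle $L$ on $\overline Z$.

The structure sheaves of $Z^{(\ell)}$ and $\overline Z^{(\ell)}$ have the same cohomology. So $L$ extends uniquely to every $\overline Z^{(\ell)}$, and defines a line bundle on the formal completion of $\overline Y$ along $\overline Z$.

We now use Grothendieck's effective Lefschetz theorem \cite[Expos\'e XII, Corollaire 3.4]{SGA}. On a Cohen-Macaulay projective threefold, it says that every vector bundle on the formal completion along an ample Cartier divisor extends to a Zariski neighbourhood of that divisor. Pull the extension of $L$ back by $\mu$, and extend it over the smooth variety $Y$. This shows that $x$ comes from $\Pic(Y)$. So $x\in M\cap M^\perp=0$, a contradiction.
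\end{proof}

Combining the last two lemmas gives the curves that we need.

\begin{proposition}\label{prop:K3}
Let $S'\subset S$ be a non-empty open set, $R_0$ a good root and $p$ a positive integer. Then there are an integer $\ell$, points $s_\nu\in S'$ and smooth rational curves $R_\nu\subset Z_{s_\nu}$ such that
\begin{enumerate}
\item $[R_\nu]\notin M$ and $[R_\nu]\equiv R_0$ modulo $p\Lambda$;
\item $|R_\nu|\to\infty$, and $R_\nu/|R_\nu|$ converges to a vector whose products with $H_1$, $H_2$ and all the $C_a$ are positive;
\item $\calO(R_\nu)$ does not extend to $Z_{s_\nu}^{(\ell)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $s$ and $\ell$ from Lemma \ref{lem:nonextension}. Since $\Xi_s$ spans $H^{1,1}(Z_s,\RR)$, there is $\xi\in\Xi_s$ with $\epsilon_{\ell,s}(\xi)\neq0$. Apply Lemma \ref{lem:roots} to $\xi$. This gives (1). It also gives (2), because $H_1$, $H_2$ and the $C_a$ are non-zero nef classes in $M$. By continuity, $\epsilon_{\ell,s_\nu}(R_\nu)\ne0$ for large $\nu$, which is (3).
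\end{proof}

Note that $\ell$ is independent of $\nu$. This will be essential below.

\section{Moving curves off the K3 surface}\label{sec:curves}

\subsection{Rigidity}

In this subsection we fix $s_0\in S$ and omit it from the notation. We also fix a smooth rational curve $R\subset Z$ with $[R]\notin M$, and non-negative integers $\ell,d_1,\dots,d_k$. We assume the following.
\begin{enumerate}
\item[(a)] The curves $C_a$ meet $R$ transversally, in pairwise disjoint sets.
\item[(b)] The bundle $\calO_Z(R)$ does not extend to $Z^{(\ell)}$.
\item[(c)] We have $d:=H_1\cdot R=\sum_ad_a>0$, and $d_a+\ell\le C_a\cdot R$ for every $a$.
\end{enumerate}
Write $L=N_{Z/Y}|_R\cong\calO_{\PP^1}(d)$. A one-parameter deformation of $R$ in $Y$ has a derivative in $H^0(N_{R/Y})$. We call the image of this derivative in $H^0(L)$ the \emph{normal velocity} of the deformation.

\begin{lemma}\label{lem:sigma}
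There is a section $\sigma\in H^0(L)$ with simple zeros, exactly $d_a$ of which lie on $C_a$, which is not the normal velocity of any deformation of $R$ in $Y$.
\end{lemma}

\begin{proof}
Let $m$ be the least integer such that $R$ does not extend to an effective Cartier divisor on $Z^{(m)}$. By (b) we have $1\le m\le\ell$. Choose an extension to $Z^{(m-1)}$, and lift its local equations to functions $g_i$ on open subsets of $Y$ covering $R$. On overlaps,
\begin{equation}\label{eq:cocycle}
g_i=u_{ij}g_j+c_{ij},
\end{equation}
where $u_{ij}$ is a unit and $c_{ij}$ vanishes to order at least $m$ along $Z$. The leading terms of the $c_{ij}$, restricted to $R$, form a cocycle. Its class
\[o\in H^1(R,\calO_R(R)\otimes L^{-m})\]
is non-zero, for otherwise the $g_i$ could be corrected to define a divisor on $Z^{(m)}$. Since $\calO_R(R)\cong\omega_R$, we may view $o$ as a non-zero linear form on $H^0(L^m)$.

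Suppose that $\varphi_\tau\colon R\to Y$ is a deformation of the inclusion with normal velocity $\sigma$. We claim that $o(\sigma^m)=0$. Expand $g_i\circ\varphi_\tau=\sum_{l\ge1}g_{i,l}\tau^l$. If $l<m$ and all earlier coefficients vanish, then \eqref{eq:cocycle} shows that the $g_{i,l}$ form a section of $\calO_R(R)=\calO_{\PP^1}(-2)$. So they vanish too. The coefficient of $\tau^m$ in \eqref{eq:cocycle} then expresses the cocycle $c_{ij}\sigma^m$ as the coboundary of $(g_{i,m})$. This proves the claim.

It remains to find $\sigma$ with the required zeros and $o(\sigma^m)\neq0$. We use the polynomial method of Alon, Nathanson and Ruzsa \cite{ANR}. Choose an affine coordinate $x$ on $R$ whose point at infinity lies on no $C_a$, and put
\[f(x_1,\dots,x_d)=o\Big(\prod_{j=1}^d(x-x_j)^m\Big).\]
This polynomial has degree at most $m$ in each variable. It is non-zero, because the powers $(x-c)^{md}$ span $H^0(L^m)$. Assign to each index $j$ a curve $C_{a(j)}$, using $C_a$ exactly $d_a$ times. Then
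\[F=f\cdot\prod_{i<j,\ a(i)=a(j)}(x_i-x_j)\]
is non-zero, and its degree in $x_j$ is at most $m+d_{a(j)}-1$. By (a) and (c), this is less than the number of points of $R\cap C_{a(j)}$. So $F$ does not vanish identically on the grid $\prod_j(R\cap C_{a(j)})$. At a point of the grid where $F\ne0$, take $\sigma=\prod_j(x-x_j)$.
\end{proof}

\begin{proposition}\label{prop:rigid}
There are pairs $(s,\Gamma)$, arbitrarily close to $(s_0,R)$, such that $\Gamma\subset Y_s$ is an admissible curve of type $([R];d_1,\dots,d_k)$.
\end{proposition}

\begin{proof}
Let $n=\dim S$. We have exact sequences
\begin{gather*}
0\longrightarrow\calO_R(R)\longrightarrow N_{R/\calZ}\longrightarrow T_{s_0}S\otimes\calO_R\longrightarrow0,\\
0\longrightarrow N_{R/\calZ}\longrightarrow N_{R/\calY}\longrightarrow L\longrightarrow0.
\end{gather*}
The connecting map $T_{s_0}S\to H^1(\calO_R(R))\cong H^2(\calO_Z)$ of the first sequence is the cup product of the Kodaira-Spencer class with $[R]$. It is non-zero, because $S\to D$ is a submersion and $[R]\notin M$. Hence $H^1(N_{R/\calZ})=H^1(N_{R/\calY})=0$.

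So the germ $\calH$ of the Douady space of $\calY$ at $R$ is smooth of dimension $n+d$. Each curve in $\calH$ lies in a fibre $Y_s$. The curves contained in $\calZ$ form a submanifold $\calH_0$ of dimension $n-1$. The map $\calH_0\to S$ is an immersion, since $H^0(\calO_R(R))=0$.

Let $\calE$ be the bundle of rank $d+1$ on $\calH$ with fibres $H^0(\Gamma,\calO_\calY(\calZ)|_\Gamma)$. The equation of $\calZ$ gives a section $\zeta$ of $\calE$ with zero locus $\calH_0$. Its derivative at $R$ is the surjection $H^0(N_{R/\calY})\to H^0(L)$. The blow-up of $\calH$ along $\calH_0$ is therefore
\[\widetilde\calH=\{(\Gamma,[\sigma'])\ :\ 0\neq\sigma'\in\calE_\Gamma,\ \zeta(\Gamma)\in\CC\sigma'\}.\]
Call its exceptional divisor $B$.

We work near the point $b=(R,[\sigma])\in B$, with $\sigma$ given by Lemma \ref{lem:sigma}. The zeros of $\sigma'$ define holomorphic maps $q_1,\dots,q_d\colon\widetilde\calH\to\calZ$, with $q_j(b)\in C_{a(j)}$. Let $\calI\subset\widetilde\calH$ be defined by the $d$ equations which say that $q_j\in C_{a(j),s}$.

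The fibre of $B\to\calH_0$ through $b$ is $\operatorname{Sym}^dR$, and the $q_j$ are local coordinates on it. Since $R$ is transverse to each $C_a$, our equations have independent differentials along this fibre. Thus $\calI$ is smooth of dimension $n$ and transverse to $B$, and $\calI\cap B$ maps isomorphically to $\calH_0$. In particular the projection $\psi\colon\calI\to S$ is an immersion on $\calI\cap B$.

Suppose that the Jacobian of $\psi$ vanishes identically near $b$. Then $\psi$ has constant rank $n-1$, and its fibre through $b$ is a smooth curve transverse to $B$. For a suitable parameter $\tau$ on this curve, we obtain a deformation $\Gamma_\tau$ of $R$ inside $Y_{s_0}$ with $\zeta(\Gamma_\tau)=\tau\sigma+O(\tau^2)$. Its normal velocity is $\sigma$, contrary to Lemma \ref{lem:sigma}.

So there are points of $\calI\setminus B$, arbitrarily close to $b$, at which $d\psi$ is invertible. Such a point is a smooth rational curve $\Gamma\subset U_s$ which meets $Z_s$ transversally at $q_1,\dots,q_d$. Each $q_j$ lies on $C_{a(j),s}$ and on none of the other curves.

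A first order deformation of $\widetilde\Gamma$ in $X_s$ continues to meet the exceptional divisors. So it induces a first order deformation of $\Gamma$ in $Y_s$ along which each $q_j$ stays on $C_{a(j),s}$. This gives an injection
\[H^0(N_{\widetilde\Gamma/X_s})\hookrightarrow\ker d\psi=0.\]
Since $\widetilde\Gamma$ is disjoint from the anticanonical divisor $Z_s$, its normal bundle has degree $-2$. As it has no sections, it is $\calO(-1)^{\oplus2}$.
\end{proof}

\subsection{Disjointness}

The curve just constructed is close to $R$. So it misses an earlier admissible curve as soon as $R$ does. We arrange this by moving the $C_a$.

\begin{lemma}\label{lem:disjoint}
Let $\Gamma(s)$ be a holomorphic family of admissible curves over a polydisc $S'\subset S$. Then there is a constant $c$ with the following property. If $\omega\in D$ and $R\subset Z_\omega$ is an irreducible curve with $H_1\cdot R>c$, then $\Gamma(s)\cap R=\emptyset$ for all $s$ in a dense open subset of the fibre $S'_\omega$.
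\end{lemma}

\begin{proof}
The points of $\Gamma(s)\cap Z_s$ form finitely many holomorphic sections $q(s)$, and it is enough to treat one of them. Embed the threefolds $Y_\omega$ in a fixed projective space. Let $J_\omega$ be the constructible set of tuples $(C'_1,\dots,C'_k,\Gamma',q')$ in which
\begin{itemize}
\item $C'_a\subset Z_\omega$ is a smooth curve with the same Hilbert polynomial as $C_a$;
\item $\Gamma'\subset Y_\omega$ is a smooth rational curve of the same degree as $\Gamma(s)$, which is transverse to $Z_\omega$ and meets it only in $\bigcup_aC'_a$;
\item $q'\in\Gamma'\cap Z_\omega$.
\end{itemize}
The $J_\omega$ are fibres of a single constructible family over a Hilbert scheme of pairs $(Y,Z)$. So the closures of the images of their irreducible components under $q'$ form a bounded family. Choose $c$ to bound the $H_1$-degrees of those closures which are curves.

Deformations of a curve on a K3 surface are linearly equivalent to it, and $\widetilde\Gamma(s)$ is rigid. Hence the tuples $(C_{1,s},\dots,C_{k,s},\Gamma(s),q(s))$, for $s\in S'_\omega$, form an open subset of $J_\omega$ in the analytic topology.

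Suppose that $q(s)\in R$ on a non-empty open subset of $S'_\omega$. Then some irreducible component of $J_\omega$ is mapped into $R$. Its image is not a point, because $q(s)$ lies on one of the $C_{a,s}$ and these move without base points. So the image is dense in $R$, and $H_1\cdot R\le c$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $\Gamma_1,\dots,\Gamma_N$ be disjoint admissible curves in some $Y_s$, where $N\geq0$. Let $p$ be a positive integer, and let $\beta=(R_0;d_1^0,\dots,d_k^0)\in G$ with $R_0$ a good root. Then, after a small change of $s$, there is a further admissible curve which is disjoint from the $\Gamma_j$ and has type congruent to $\beta$ modulo $pG$.
\end{proposition}

\begin{proof}
Let $S'$ be a polydisc around $s$ over which the $\Gamma_j$ extend and stay disjoint. Take $\ell$, $s_\nu$ and $R_\nu$ from Proposition \ref{prop:K3}. Then $H_1\cdot R_\nu$ and all the $C_a\cdot R_\nu$ tend to infinity, and
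\[\theta_\nu=\frac{H_1\cdot R_\nu}{(H_1+H_2)\cdot R_\nu}\]
converges to a number strictly between $0$ and $1$.

For $a<k$, choose an integer $d_a\equiv d_a^0 \pmod p$ within distance $p$ of $\theta_\nu\,C_a\cdot R_\nu$. Define $d_k$ by $\sum_ad_a=H_1\cdot R_\nu$. Then $d_k\equiv d_k^0\pmod p$. By \eqref{eq:dss}, $d_k$ is within distance $kp$ of $\theta_\nu\,C_k\cdot R_\nu$. Since $\ell$ is fixed, for large $\nu$ we have $0\le d_a\le C_a\cdot R_\nu-\ell$ for all $a$. So conditions (b) and (c) hold.

Fix a large $\nu$, and move $s_\nu$ to a general point of its fibre in $S'\to D$. This does not change $Y$, $Z$ or $R_\nu$. Condition (a) now holds by Bertini's theorem, and $R_\nu$ misses every $\Gamma_j$ by Lemma \ref{lem:disjoint}. Proposition \ref{prop:rigid} supplies the new curve. Its type differs from $\beta$ by an element of $G\cap p(\Lambda\oplus\ZZ^k)=pG$.
\end{proof}

\section{Conifold transitions}\label{sec:transitions}

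\subsection{The main theorem}

We will need the smoothing criterion mentioned in the introduction.

\begin{theorem}\cite{F1,F2,Ti}\label{thm:friedman}
Let $\Gamma_1,\dots,\Gamma_N$ be disjoint $(-1,-1)$-curves in a Calabi-Yau threefold $V$. Suppose that $\sum_j\lambda_j[\Gamma_j]=0$ in $H_2(V,\CC)$, with every $\lambda_j\neq0$. Then the nodal threefold obtained by contracting the $\Gamma_j$ can be smoothed to a compact complex manifold with trivial canonical bundle.
\end{theorem}

The results of the previous sections now give our main theorem.

\begin{theorem}\label{thm:main}
Let $V$ be a Calabi-Yau threefold with a Tyurin degeneration of Fano type and of rank at most $19$. Then $V$ is simply connected. For every sufficiently large $N$, it is deformation equivalent to a Calabi-Yau threefold $V'$ containing $N$ disjoint $(-1,-1)$-curves such that
\begin{enumerate}
\item the curves generate $H_2(V',\ZZ)$;
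\item their contraction can be smoothed to a compact complex manifold with trivial canonical bundle, which is diffeomorphic to $\#_g(S^3\times S^3)$ for
\[g=N+1+h^{2,1}(V)-h^{1,1}(V).\]
\end{enumerate}
\end{theorem}

\begin{proof}
The elements $(R_0;d^0)\in G$ with $R_0$ a good root generate $G$. Indeed, their span surjects onto $\Lambda$ by Lemma \ref{lem:good}. It contains the kernel of $G\to\Lambda$, as one sees by taking differences of elements with the same $R_0$.

Suppose that we have disjoint admissible curves whose types generate a proper subgroup $G'\subset G$. Choose a prime $p$ and a non-zero homomorphism $\chi\colon G\to\ZZ/p$ which kills $G'$. Some generator $\beta$ as above has $\chi(\beta)\ne0$. By Proposition \ref{prop:step}, we can add a disjoint admissible curve whose type is not in $G'$. Since $G$ is finitely generated, after finitely many steps the types generate $G$.

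Run this process a second time, starting again from $G'=0$, while keeping the new curves disjoint from the old. Then add any number of further curves. For every large $N$, we obtain $N$ disjoint admissible curves in some $Y_s$, whose types generate $G$ even when any one curve is omitted. Each curve therefore occurs with non-zero coefficient in some linear relation among the types. A general combination of these relations has no zero coefficient.

Take $V'=V_{s,t}$ for small $t\neq0$. By Propositions \ref{prop:family} and \ref{prop:topology}, $V'$ is deformation equivalent to $V$ and simply connected. It contains $N$ disjoint $(-1,-1)$-curves which satisfy (1) and the hypothesis of Theorem \ref{thm:friedman}. Let $V''$ be the smoothing of their contraction.

Topologically, $V''$ is obtained from $V'$ by replacing a neighbourhood $S^2\times D^4$ of each curve by $D^3\times S^3$. Removing the curves does not change $\pi_1$ or $H_2$. Filling in attaches a $3$-cell along a sphere homologous to each curve, and then $6$-cells. So $V''$ is simply connected and $H_2(V'',\ZZ)=0$. A closed $2$-connected smooth $6$-manifold is diffeomorphic to $\#_g(S^3\times S^3)$ for some $g$ \cite{Wa}. Comparing Euler numbers gives
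\[2-2g=2\big(h^{1,1}(V)-h^{2,1}(V)\big)-2N.\qedhere\]
\end{proof}

\subsection{Unions of Fano threefolds}

Let $Y_1$ and $Y_2$ be smooth Fano threefolds with a common smooth anticanonical divisor $Z$. Assume that $Y_1\cup_ZY_2$ is projective, so that there are ample classes $A_i$ on $Y_i$ which agree on $Z$.

A sum of two ample classes on a K3 surface is base-point free \cite{SD}. So there is a smooth curve $C\in|H_1+H_2|$, which is connected and has genus at least $2$. Let $X_1$ be the blow-up of $Y_1$ along $C$, with exceptional divisor $E$. The normal bundles of $Z$ in $X_1$ and $Y_2$ are dual. For large $n$, the classes $nA_1-K_{Y_1}-E$ and $nA_2+K_{Y_2}$ are ample and agree on $Z$. By \cite[Theorem 4.2]{KN}, the union $X_1\cup_ZY_2$ is the central fibre of a Tyurin degeneration. We call its general fibre the \emph{smoothing} of $Y_1\cup_ZY_2$.

\begin{corollary}\label{cor:fano}
The conclusions of Theorem \ref{thm:main} hold for the smoothing of every projective union of two smooth Fano threefolds along a smooth anticanonical divisor.
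\end{corollary}

\begin{proof}
The space $M_\QQ$ is spanned by the images of $\Pic(Y_1)$ and $\Pic(Y_2)$. Each has rank at most $10$, by the classification of Mori and Mukai \cite{MM}, and they share an ample class. So $\rho\le19$.
\end{proof}

\begin{corollary}\label{cor:examples}
The conclusions of Theorem \ref{thm:main} hold for
\begin{enumerate}
\item every smooth anticanonical divisor in a smooth projective fourfold $F$ with $-K_F=L_1+L_2$, where $L_1$ and $L_2$ are ample and base-point free;
\item every double cover of a smooth Fano threefold $Y$ branched along a smooth member of $|-2K_Y|$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), take general sections $f_1$, $f_2$ and $f$ of $L_1$, $L_2$ and $-K_F$, and consider the family $f_1f_2=tf$. Its central fibre is a union of two Fano threefolds. For small $t$, its total space is singular only along the smooth curve $C=\{t=f=f_1=f_2=0\}$, where it has transverse nodes. As in \cite[Section 3.1]{DHT}, blowing up one component of the central fibre resolves these singularities and replaces that component by its blow-up along $C$. This is a degeneration of the kind in Corollary \ref{cor:fano}.

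In (2), let $f$ define a smooth anticanonical K3 surface $Z$, which exists by Shokurov's theorem \cite{Sh}. The system $|-2K_Y|$ is base-point free, since it contains $2Z$ and restricts onto a base-point free system on $Z$. Let $f'$ be a general section of $-2K_Y$. The same argument then applies to the family $(w-f)(w+f)=tf'$ in the total space of $-K_Y$.

In each case, all the smooth members in question are deformation equivalent.
\end{proof}

\begin{example}
A quintic degenerates to the union of a hyperplane and a quartic. Here $h^{1,1}=1$ and $h^{2,1}=101$, so Theorem \ref{thm:main} gives $g=N+101$. This agrees with Friedman's examples \cite{F2}.
\end{example}

\section{Discussion}\label{sec:discussion}

Theorem \ref{thm:main} does not prove Reid's conjecture for all Calabi-Yau threefolds, or even for all those with a Tyurin degeneration. It also says nothing about the irreducibility of the moduli of complex structures on $\#_g(S^3\times S^3)$.

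Each of our hypotheses has a specific role. The bound $\rho\le19$ allows the K3 surface to acquire new rational curves. The semi-Fano condition ensures that the homology of $V$ is carried by a neighbourhood of $Z$ and the exceptional divisors, and that some line bundles on $Z$ fail to extend to its infinitesimal neighbourhoods. The positive genus of the $C_a$ lets us move them, which gives both transversality and disjointness. The last of these hypotheses seems the most likely to be removable.

\begin{question}
Does Theorem \ref{thm:main} remain true when some of the blown up curves are rational?
\end{question}

\begin{thebibliography}{99}

\bibitem{ANR} N. Alon, M. B. Nathanson and I. Ruzsa, \emph{The polynomial method and restricted sums of congruence classes}, J. Number Theory \textbf{56} (1996).

\bibitem{AGNT} L. B. Anderson, J. Gray, R. Nally and W. Taylor, \emph{An elliptic approach to Reid's fantasy}, arXiv:2606.08427.

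\bibitem{Ar} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968).

\bibitem{Be} A. Beauville, \emph{Fano threefolds and K3 surfaces}, The Fano Conference, Univ. Torino, 2004.

\bibitem{Cl} H. Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES \textbf{58} (1983).

\bibitem{CHNP} A. Corti, M. Haskins, J. Nordstr\"om and T. Pacini, \emph{Asymptotically cylindrical Calabi-Yau 3-folds from weak Fano 3-folds}, Geom. Topol. \textbf{17} (2013).

\bibitem{DHT} C. F. Doran, A. Harder and A. Thompson, \emph{Mirror symmetry, Tyurin degenerations and fibrations on Calabi-Yau manifolds}, String-Math 2015, Proc. Sympos. Pure Math. \textbf{96} (2017).

\bibitem{EJS} T. Ekedahl, T. Johnsen and D. E. Sommervoll, \emph{Isolated rational curves on K3-fibered Calabi-Yau threefolds}, Manuscripta Math. \textbf{99} (1999).

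\bibitem{FP} S. Felten and A. Petracci, \emph{The logarithmic Bogomolov-Tian-Todorov theorem}, Bull. London Math. Soc. \textbf{54} (2022).

\bibitem{F1} R. Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. \textbf{274} (1986).

\bibitem{F2} R. Friedman, \emph{On threefolds with trivial canonical bundle}, Proc. Sympos. Pure Math. \textbf{53} (1991).

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{SGA} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{Ka} S. Katz, \emph{On the finiteness of rational curves on quintic threefolds}, Compositio Math. \textbf{60} (1986).

\bibitem{KN} Y. Kawamata and Y. Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi-Yau varieties}, Invent. Math. \textbf{118} (1994).

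\bibitem{Kl} H. P. Kley, \emph{Rigid curves in complete intersection Calabi-Yau threefolds}, Compositio Math. \textbf{123} (2000).

\bibitem{Kn} A. L. Knutsen, \emph{Smooth, isolated curves in families of Calabi-Yau threefolds in homogeneous spaces}, J. Korean Math. Soc. \textbf{50} (2013).

\bibitem{Le} N.-H. Lee, \emph{Calabi-Yau construction by smoothing normal crossing varieties}, Internat. J. Math. \textbf{21} (2010).

\bibitem{LT} P. Lu and G. Tian, \emph{The complex structure on a connected sum of $S^3\times S^3$ with trivial canonical bundle}, Math. Ann. \textbf{298} (1994).

\bibitem{MM} S. Mori and S. Mukai, \emph{Classification of Fano 3-folds with $B_2\ge2$}, Manuscripta Math. \textbf{36} (1981); erratum, \textbf{110} (2003).

\bibitem{Og} K. Oguiso, \emph{Two remarks on Calabi-Yau Moishezon threefolds}, J. Reine Angew. Math. \textbf{452} (1994).

\bibitem{Re} M. Reid, \emph{The moduli space of 3-folds with $K=0$ may nevertheless be irreducible}, Math. Ann. \textbf{278} (1987).

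\bibitem{SD} B. Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. \textbf{96} (1974).

\bibitem{Sh} V. V. Shokurov, \emph{Smoothness of the general anticanonical divisor on a Fano 3-fold}, Math. USSR-Izv. \textbf{14} (1980).

\bibitem{Ti} G. Tian, \emph{Smoothing 3-folds with trivial canonical bundle and ordinary double points}, Essays on Mirror Manifolds, International Press, 1992.

\bibitem{Ty} A. N. Tyurin, \emph{Fano versus Calabi-Yau}, The Fano Conference, Univ. Torino, 2004.

\bibitem{Wa} C. T. C. Wall, \emph{Classification problems in differential topology V: On certain 6-manifolds}, Invent. Math. \textbf{1} (1966).

\end{thebibliography}
\end{document}
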